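\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{exs}[subsubsection]{Examples}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\bD}{\mathbb D}
\newcommand{\bB}{\mathbb B}
\newcommand{\bS}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fp}{\mathfrak p}
\newcommand{\kt}{\widetilde k}
\newcommand{\an}{\mathrm{an}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Map}{Map}
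\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Tame Topology for Fields with Analytic Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Berkovich spaces of subanalytic sets, that is, of the sets
definable in an algebraically closed valued field with separated analytic
structure. The structure comes from a complete discretely valued field with
countable residue field, for example $\bQ_p$ or $\bF_q((t))$. A topological
cell decomposition is proved for all definable sets, with no restriction on
the characteristic or the residue characteristic. We deduce that locally
closed definable sets are locally contractible, and that closed ones have the
homotopy type of a finite CW complex. The latter is also shown for tubes and
other generic fibres of affine special formal schemes. For semialgebraic sets
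such finiteness theorems are due to Hrushovski and Loeser. Their deformation
retraction is replaced here by an argument from shape theory.
\end{abstract}

\maketitle

\section{Introduction}

Some history will explain the problem. Let $k$ be a complete discretely valued
field with valuation ring $R$, and let $K$ be the completion of its algebraic
closure. The elements of the rings $R\la\xi\ra[[\rho]]$ are functions on
products of closed and open unit discs of $K$. The sets which are first order
definable from these functions are the non-archimedean counterparts of the
real subanalytic sets. Their theory starts with \cite{DD} for $p$-adic fields
and with \cite{Lip} for algebraically closed fields. In \cite{CLR} and
\cite{CL} it was made part of a general theory of fields with analytic
structure, with quantifier elimination for algebraically closed fields of any
characteristic and with a cell decomposition in characteristic zero. That
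decomposition is designed for integration. The questions which triangulation
answers over $\bR$ have to be asked, not of a definable set $X$, which is
totally disconnected, but of its Berkovich space $X^\an$.

In \cite{Ber2} it was shown that smooth analytic spaces are locally
contractible. In \cite{HL} it was shown that the Berkovich space of a
semialgebraic subset of a quasi-projective variety is locally contractible and
retracts onto a finite simplicial complex. The proof is model theoretic, and
it takes place in the pure valued field.

Without smoothness or algebraicity, the published results known to us concern
particular invariants. In \cite{Poi} the connected components of the sets
$\{|f|\geq\epsilon\}$ in an affinoid space are shown to vary tamely with
$\epsilon$. In \cite{Duc} tropicalizations of compact analytic spaces are shown
to be polyhedra. In \cite{Mar} and \cite{Ber4} finiteness theorems are proved
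for the \'etale cohomology of certain semianalytic sets and of generic fibres
of special formal schemes.

A definable set need not be an analytic space. For $h\in R[[x]]$, consider the
subset
\begin{equation}\label{graph}
\{|x|<1,\ y=h(x)\}\ \cup\ \{|x|=1\}
\end{equation}
of the Berkovich unit bidisc. It is closed and definable. If the reduction of
$h$ is transcendental, then the first part is a curve which accumulates at the
Gauss point of the bidisc, and $h$ has no meaning on the second part.
Quantifier elimination cuts any definable set into parts like these, but it
does not tell us how the parts are glued together.

In this paper we prove the following, for $k$ with countable residue field and
of any characteristic.
\begin{itemize}
\item[(1)] The Berkovich space of every definable set is a finite union of
\emph{cells}, each of which maps properly onto an open convex polyhedron with
fibres of trivial shape (Theorem \ref{CD}).
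\item[(2)] If it is locally closed, then it is an absolute neighborhood
retract (ANR), and in particular it is locally contractible. If it is closed,
then it has the homotopy type of a finite CW complex (Theorem \ref{main}).
\item[(3)] The sublevel sets of a continuous definable norm function on a
closed definable set change their homotopy type only finitely often. Generic
fibres of affine special formal schemes have finite homotopy type (Theorem
\ref{sublevel} and Corollary \ref{special}).
\end{itemize}
Statement (2) applies, for example, to the image of any morphism from a
compact strictly analytic space to an affinoid space. What we do not prove is
listed in Remark \ref{limits}.

We build no global retraction. Cells are produced one stratum at a time, with
no control over how they fit together, and shape theory shows that no control
is needed. The cells come from an induction on dimension, by means of
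fibrations in curves. Two earlier ideas are essential there. From \cite{HL} we
take the notion of forward branching and the definability of the space of
stably dominated types on an algebraic curve. To make our curves algebraic we
follow Gabber's proof of local uniformization \cite[Expos\'es IV, V]{Gab},
which combines Epp's theorem, a generically \'etale projection and an
approximation argument. The projection has to be chosen anew on each finite
cover that occurs, and it cannot be assumed to respect a group action. The
induction is arranged so that this does no harm.

Section \ref{cells} contains the general topology. In Section \ref{defsets} we
give the basic definitions and relate definable sets to special algebras.
Families of covers of the open disc are analyzed in Section \ref{curves}. The
cell decomposition is proved in Section \ref{decomp}, and its consequences are
drawn in Section \ref{results}.

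\subsection*{Notation}
Throughout, $k$ is a complete discretely valued field with valuation ring $R$,
prime element $\pi$, and countable perfect residue field $\kt$. Perfectness is
no restriction, since one can adjoin compatible $p$-power roots of lifts of a
$p$-basis and complete, without changing $K$. We replace $k$ by finite
extensions when convenient.

Analytic spaces are Berkovich spaces over $K$, unless we say otherwise, and
$\bD^n$ is the closed unit polydisc. A \emph{geometric point} above a point $x$
is an embedding of $\cH(x)$ in a complete algebraically closed field $L$. As
$K$ has a countable dense subset, the Berkovich affine space of dimension $n$
embeds in $\bR^{2n+1}$ \cite{HLP}. Thus all the spaces that we decompose are
separable, metrizable and finite dimensional, and we assume this in Section
\ref{cells}.

\section{Cells}\label{cells}

\subsection{Results from shape theory}
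Call a map $X\to Y$ of compact spaces an \emph{equivalence} if
$\Map(Y,M)\to\Map(X,M)$ is a weak homotopy equivalence for every metrizable ANR
$M$. These are the strong shape equivalences, see \cite{DN}. They have the two
out of three property and include the homotopy equivalences. An equivalence
between compact ANRs is a homotopy equivalence. A compact space has
\emph{trivial shape} if its map to a point is an equivalence. A proper
surjection is \emph{cell-like} if its fibres have trivial shape. We use three
facts.
\begin{itemize}
\item[(S1)] For $A$ closed in $X$, the restriction $\Map(X,M)\to\Map(A,M)$ is a
Serre fibration, by the homotopy extension theorem \cite{Bor}. Hence if
$X=A\cup B$ with $A,B$ closed, and $A\cap B\subset B$ is an equivalence, then
so is $A\subset X$.
\item[(S2)] If $X_1\supset X_2\supset\cdots$ are compact and all the inclusions
are equivalences, then so is $\bigcap X_i\subset X_1$. Indeed, maps and
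homotopies into an ANR extend from $\bigcap X_i$ to some $X_i$.
\item[(S3)] A cell-like map between finite dimensional compact metrizable spaces
is an equivalence \cite{Sher}, \cite{DS}. Hence, for the spaces we consider, a
composition of cell-like maps is cell-like.
\end{itemize}

\subsection{Definitions}

\begin{defn}[Filtered partition]
A partition $Y_1,\dots,Y_N$ of a space $Y$ is \emph{filtered} if each
$Y_1\cup\dots\cup Y_i$ is closed in $Y$.
\end{defn}

A filtered partition induces one on any union of its parts. If each part is
given a filtered partition in turn, the result is a filtered partition of $Y$.

\begin{defn}[Cell]
A \emph{cell} is a locally compact space $C$ together with a cell-like map
$\tau\colon C\to\Delta$ onto a nonempty, relatively open, convex polyhedron
$\Delta$ in some $\bR^N$. Its \emph{rank} is $\dim\Delta$. A function
$\mu\colon C\to\bR_{\geq0}$ is \emph{monomial} if it is identically zero or if
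$\log\mu=\ell\circ\tau$ with $\ell$ affine. A \emph{cell decomposition} is a
filtered partition into cells.
\end{defn}

Cells are connected. Let $\mu_1,\dots,\mu_s$ be monomial on $C$. The
hyperplanes on which two of the corresponding affine functions agree cut
$\Delta$ into relatively open convex polyhedra. Listed by increasing dimension,
their preimages form a cell decomposition of $C$. On each new cell the $\mu_i$
are \emph{ordered}: for all $i,j$, one of the relations $<$, $=$, $>$ holds
between $\mu_i$ and $\mu_j$ throughout the cell. We call this process
\emph{subdividing}.

\begin{lem}\label{roots}
Let $\mu_1,\dots,\mu_s$ be ordered monomial functions on a cell $C$. Let $C'$ be
connected, and let $q\colon C'\to C$ and $\phi\colon C'\to\bR$ be continuous. If
$\phi(c)$ is one of the $\mu_i(q(c))$ for every $c$, then $\phi=\mu_i\circ q$
for a single $i$.
\end{lem}
\begin{proof}
The closed sets $\{\phi=\mu_i\circ q\}$ cover $C'$, and any two of them are
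equal or disjoint.
\end{proof}

\begin{rem}\label{newton}
We apply this to $\phi=|f|$, where $f$ satisfies an equation
$f^N+a_1f^{N-1}+\dots+a_N=0$ and the $|a_i|$ are monomial on $C$. Put $a_0=1$.
At each point, $|f|$ is $0$ or one of the $|a_j/a_i|^{1/(j-i)}$ with $i<j$ and
$a_i\neq0$. These functions are monomial, and they become ordered after
subdividing.
\end{rem}

\subsection{Attaching cells}

\begin{lem}\label{attach}
Let $Z$ be compact, let $Z'\subset Z$ be closed, and let
$\tau\colon Z\setminus Z'\to V$ be cell-like.
\begin{itemize}
\item[(i)] Suppose that $V=\bR^d$ and that there is an equivalence from $Z'$ to
a finite CW complex $Q'$. Then there is an equivalence from $Z$ to a finite CW
complex which has the cells of $Q'$ and one more, of dimension $d$.
\item[(ii)] If $V=\bR^{d-1}\times[0,\infty)$, then $Z'\subset Z$ is an
equivalence.
\end{itemize}
\end{lem}
\begin{proof}
For $r>0$ put $N_r=Z'\cup\tau^{-1}\{\|v\|\geq r\}$. This set is compact, and
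$\bigcap_rN_r=Z'$. For $r<r'$, the inclusion of $\tau^{-1}\{\|v\|=r'\}$ in the
compact set $\tau^{-1}\{r\leq\|v\|\leq r'\}$ is an equivalence by (S3). So
$N_{r'}\subset N_r$ is an equivalence by (S1), and $Z'\subset N_1$ is one by
(S2). Let $\bB$ and $\bS$ be the subsets $\|v\|\leq1$ and $\|v\|=1$ of $V$. Then
\[
Z=N_1\cup\tau^{-1}\bB,\qquad N_1\cap\tau^{-1}\bB=\tau^{-1}\bS .
\]
In case (ii), $\bS\subset\bB$ is a homotopy equivalence, and we conclude by
(S3) and (S1).

In case (i), the given equivalence extends to an equivalence
$u\colon N_1\to Q'$. By (S3), the restriction of $u$ to $\tau^{-1}\bS$ is
homotopic to $\alpha\circ\tau$ for some $\alpha\colon\bS\to Q'$. By homotopy
extension we may assume that it equals $\alpha\circ\tau$. Then $u$ and $\tau$
glue to a map $Z\to Q'\cup_\alpha\bB$. On mapping spaces into $M$ this map
induces
\[
\Map(Q',M)\times_{\Map(\bS,M)}\Map(\bB,M)\longrightarrow
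\Map(N_1,M)\times_{\Map(\tau^{-1}\bS,M)}\Map(\tau^{-1}\bB,M).
\]
Both sides are pullbacks along fibrations, and the three comparison maps are
weak equivalences. So the map is an equivalence. Finally, $Q'\cup_\alpha\bB$ is
homotopy equivalent to a CW complex with the stated cells.
\end{proof}

\begin{cor}\label{finiteshape}
A compact space with a cell decomposition admits an equivalence to a finite CW
complex, which has one $d$-cell for each cell of rank $d$.
\end{cor}

The proof of the next proposition is a variant of the classical method of
partial realizations.

\begin{prop}\label{ANR}
Let $Z$ be compact. Suppose that each point has a basis of closed neighborhoods
which admit equivalences to finite CW complexes. Then $Z$ is an ANR.
\end{prop}
\begin{proof}
Embed $Z$ in $\bR^N$, and write $O_\eta$ for its open $\eta$-neighborhood. Let
$V$ be a closed neighborhood of $z$ in $Z$ with an equivalence $u\colon V\to Q$
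to a finite complex. Then $u$ is null-homotopic on a smaller closed
neighborhood $V'$. For any open $O\supset V$ in $\bR^N$, the inclusion $V\to O$
factors through $u$ up to homotopy. So $V'$ contracts in $O$, and hence so does
a neighborhood of $V'$ in $\bR^N$. Cover $Z$ by the interiors of finitely many
such $V'$, with the sets $V$ of small diameter, and take a Lebesgue number. We
obtain:
\begin{itemize}
\item[($*$)] For each $\epsilon>0$ there is $\delta(\epsilon)\in(0,\epsilon)$
such that for each $\eta>0$ there is $\theta(\epsilon,\eta)\in(0,\eta)$ with the
following property. Every subset of $O_{\theta(\epsilon,\eta)}$ of diameter
$<\delta(\epsilon)$ contracts in a subset of $O_\eta$ of diameter $<\epsilon$.
\end{itemize}
Fix $n\geq 1$, and let $\bB$ be the closed $n$-ball. We deduce:
\begin{itemize}
\item[($**$)] For each $\epsilon>0$ there is $\delta>0$ such that, for every
$\eta>0$, any $g\colon\bB\to O_\delta$ with $g(\partial\bB)\subset Z$ is within
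$\epsilon$ of a map $g'\colon\bB\to O_\eta$ which agrees with $g$ on
$\partial\bB$.
\end{itemize}
Put $\epsilon_n=\epsilon/3$, $\epsilon_{j-1}=\delta(\epsilon_j)/3$ and
$\delta=\epsilon_0/3$. Put $\eta_n=\eta$ and
$\eta_{j-1}=\theta(\epsilon_j,\eta_j)$. Triangulate $\bB$ so that $g$ sends each
simplex to a set of diameter $<\delta$. Let $g'=g$ on $\partial\bB$, and send
each other vertex $v$ to a point of $Z$ nearest to $g(v)$. By ($*$) we can
extend $g'$ one skeleton at a time, so that each $j$-simplex goes to a subset of
$O_{\eta_j}$ of diameter $<\epsilon_j$. This proves ($**$).

Now let $\delta_i$ correspond to $2^{-i}\epsilon$ in ($**$), with
$\delta_i\to0$ and $\delta_1<\epsilon$. A map $\partial\bB\to Z$ with image of
diameter $<\delta_1$ extends, by coning, to $g_1\colon\bB\to O_{\delta_1}$. By
($**$) we get maps $g_i\colon\bB\to O_{\delta_i}$ with the same boundary values
and with $\|g_{i+1}-g_i\|<2^{-i}\epsilon$. Their limit maps $\bB$ onto a subset
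of $Z$ of diameter at most $3\epsilon$. So $Z$ is locally $n$-connected for
every $n$. Being finite dimensional, it is an ANR \cite[Chapter V]{Bor}.
\end{proof}

\section{Definable sets and special algebras}\label{defsets}

\subsection{Definitions}
The rings $A_{m,n}=R\la\xi_1,\dots,\xi_m\ra[[\rho_1,\dots,\rho_n]]$ form a
separated Weierstrass system \cite[Example 4.4(1)]{CL}. Every complete
extension of $k$ has an analytic structure for this system, given by summing
the series. Let $\cL$ be the language of valued fields with the inverse
($0^{-1}=0$), with constants for the elements algebraic over $k$, and with
symbols for the elements of the $A_{m,n}$. These symbols are interpreted as
zero outside their natural domains. \emph{Definable} means definable in $\cL$.

The algebraically closed, nontrivially valued fields with this analytic
structure eliminate quantifiers in $\cL$, uniformly in the field; see
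\cite[Theorem 4.2]{LR} and \cite[Theorem 4.5.15]{CL}. In particular, $K$ is an
elementary substructure of each complete algebraically closed extension $L$.

\begin{defn}[Berkovich space of a definable set]
Let $X\subset(K^\circ)^n$ be definable. Then $X^\an$ is the subspace of $\bD^n$
consisting of the points whose geometric points satisfy a formula defining $X$.
We call $X$ \emph{closed}, resp.~\emph{locally closed}, if $X^\an$ is so in
$\bD^n$.
\end{defn}

A term $f$ in $n$ variables can be evaluated in each $\cH(x)$, and so it gives
a function $|f|\colon\bD^n\to\bR_{\geq0}$, in general discontinuous. By
quantifier elimination, $X^\an$ is a Boolean combination of sets
$\{|f|\leq|g|\}$ with $f,g$ terms.

\begin{exs}\label{examples}
(1) Semialgebraic subsets of $(K^\circ)^n$ with algebraic parameters are
definable. The closed ones include a basis of neighborhoods of each point of
$\bD^n$.

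(2) Let $\phi$ be a morphism from a compact strictly $k$-analytic space $Y$ to
the unit polydisc. Then $X=\phi(Y(K))$ is definable. A nonempty strictly
affinoid space over $L$ has an $L$-point, so $X^\an$ is the image of $Y_K$.
Hence $X$ is closed.

(3) Let $W$ be the zero set of an ideal of $A_{m,n}$ in the region
$\max|\rho_j|<1$ of $\bD^{m+n}$. Then $W$ is locally closed, and
$W\cup\{\max|\rho_j|=1\}$ is closed. The set (\ref{graph}) is of this kind.
\end{exs}

\subsection{Special algebras}\label{specialalg}
A \emph{special algebra} is a quotient $A$ of some $A_{m,n}$. We recall some
standard properties; see \cite[Section 1]{Ber3}, \cite[Section 7]{dJ} and
\cite{Val}. The ring $A$ is excellent, and it is complete with respect to its
Jacobson radical $J$. The quotient $A/J$ is of finite type over $\kt$. Finite
$A$-algebras are special. We write $\cY(A)$ for the generic fibre of $A$ over
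$K$, which is the space $W$ of Example \ref{examples}(3), and we put
\[
d(A)=\dim\cY(A)=\dim A[1/\pi],\qquad e(A)=\dim A/J .
\]
If $A$ is a domain in which $\pi\neq0$, then all its maximal ideals have height
$d(A)+1$. Units of $A$ have absolute value $1$ on $\cY(A)$.

For $g\in A$, let $A\{1/g\}$ be the $J$-adic completion of $A[1/g]$, and let
$\widehat A_g$ be the $(J,g)$-adic completion of $A$. Both are special. Their
generic fibres are the closed subset $\{|g|=1\}$ and the open subset
$\{|g|<1\}$ of $\cY(A)$. By excellence, $A\to A\{1/g\}$ is a regular
homomorphism.

\begin{defn}
A special algebra $A$ is \emph{decomposable} if, for all $f_1,\dots,f_r\in A$,
the space $\cY(A)$ has a cell decomposition such that each $|f_i|$ is monomial
on each cell.
\end{defn}

\begin{defn}[Chart]
A \emph{chart} for a set $S\subset\bD^n$ consists of a special algebra $A$, an
element $b\in\pi A$, a morphism $\cY(A)\to\bD^n$ which embeds $\{b\neq0\}$ as an
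analytic domain, and a set $T\subset\{b\neq0\}$ with image $S$. We require that
$T$ be defined by finitely many inequalities $|a|\leq|a'|$ or $|a|<|a'|$ with
$a,a'\in A$.
\end{defn}

\begin{lem}\label{charts}
Let $f_1,\dots,f_r$ be terms in $n$ variables. After a finite extension of $k$,
there is a filtered partition of $\bD^n$ such that each part has a chart in
which the $f_i$ are given on $T$ by elements of $A[1/b]$.
\end{lem}
\begin{proof}
We may assume that all constants are in $k$. Start with $A=A_{n,0}$ and
$b=\pi$, and add one subterm at a time. Sums and products need no change of
chart. To add the inverse of $a/b^N$, split $T$ into its closed part $\{a=0\}$,
where the new term is zero, and its open part $\{a\neq0\}$, where we replace $b$
by $ab$.

To add $F(a_1/b^N,\dots;a'_1/b^N,\dots)$ with $F$ a separated power series,
split $T$ successively according to the conditions $|a_i|\leq|b^N|$ and
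$|a'_j|<|b^N|$. Each step cuts a part into a closed and an open subset. Where
one of the conditions fails, the new term is zero. Where they all hold, replace
$A$ by
\[
A\la\xi\ra[[\rho]]/(b^N\xi_i-a_i,\ b^N\rho_j-a'_j)_{i,j},
\]
with $A\la\xi\ra$ the $J$-adic completion of $A[\xi]$. Over $\{b\neq0\}$, the
generic fibre of this algebra is the analytic domain defined by the conditions.
The new term is the class of $F(\xi,\rho)$.
\end{proof}

\section{Covers of the open disc}\label{curves}

The aim of this section is Proposition \ref{relative}, the inductive step of the
cell decomposition.

\subsection{A single curve}
Let $L$ be a complete algebraically closed extension of $K$. Let $P\in L[t,y]$
be monic in $y$, with nonzero discriminant. Let $q$ be the projection from the
Berkovich curve $P=0$ to the $t$-line over $L$. Write $\eta_{b,r}$ for the point
of the line given by the closed disc with center $b$ and radius $r$, and put
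\[
\nu(b,r)=\#\,q^{-1}(\eta_{b,r}).
\]

We use the structure theory of curves freely \cite[Chapter 4]{Ber1},
\cite{BPR}. The line is a tree, ordered by inclusion of discs. The map $q$ is
finite and open, and the branches at a point $v$ map onto the branches at
$q(v)$. The preimage of a path $[\eta_{b,r},\infty]$ in the smooth projective
model of the curve is a finite graph. Call a branch at $v$ \emph{ascending} if
it maps to the branch pointing towards $\infty$. Call a non-rigid point a
\emph{fork} if it has at least two ascending branches; these are the forward
branching points of \cite{HL}. Forks are of type 2. There is a fork above
$\eta_{b,r}$ if and only if $\nu(b,r')>\nu(b,r)$ for all $r'$ slightly larger
than $r$.

\begin{lem}\label{forks}
The number of forks is bounded in terms of the total degree of $P$.
\end{lem}
\begin{proof}
Take $m$ forks, and let $\Gamma$ be the preimage, in the smooth projective
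model, of the union of the paths from their images to $\infty$. Orient the edges
of this finite graph upwards. Each vertex not above $\infty$ has an outgoing
edge, and each of the forks has at least two. So the first Betti number of
$\Gamma$ is at least $m-\deg_yP$. It is at most the sum of the genera of the
components of the curve.
\end{proof}

\begin{defn}[Good pair]\label{good}
A pair $(Z,D)$ of finite subsets of $L$ is \emph{good for $P$} if:
\begin{itemize}
\item[(a)] $0\in Z$, the set $D$ contains $1$ and all differences of elements of
$Z$, and $P(b,y)$ is separable for all $b\in L\setminus Z$ with $|b|<1$;
\item[(b)] $\nu(b,r')\leq\nu(b,r)$ whenever $|b|<1$ and
$0<r<r'\leq\min_{z\in Z}|b-z|$;
\item[(c)] for $z\in Z$, the function $\nu(z,\cdot)$ is constant on every
interval of positive radii which is disjoint from $|D|$.
\end{itemize}
In (b) and (c) it is equivalent to let the radii range over $|L^\times|$.
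\end{defn}

Condition (b) says that there is no fork above a closed disc which is contained
in $\{|t|<1\}\setminus Z$. It is preserved when $Z$ is enlarged. For fixed $Z$,
condition (c) is preserved when $D$ is enlarged.

\begin{defn}[Pieces]
Let $(Z,D)$ be good, and let $z\in Z$ with $|z|<1$. A \emph{node} with center
$z$ is a set
\[
\{\,|t-z|=r,\ \ |t-z'|\geq r\text{ for all }z'\in Z\,\},\qquad r\in|D|,\quad
0<r<1 .
\]
An \emph{annulus} with center $z$ is a set $\{r<|t-z|<r'\}$, where
$0\leq r<r'\leq1$ are consecutive elements of $|D|$. Nodes and annuli are called
\emph{pieces}.
\end{defn}

By considering $\min_z|t-z|$ one sees that the pieces form a partition of
$\{|t|<1\}\setminus Z$. On a piece with center $z$ we have
\begin{equation}\label{distance}
|t-z'|=\max(|t-z|,|z-z'|)\qquad(z'\in Z),
\end{equation}
and for each $z'$ the maximum is attained by the same entry throughout the
piece.

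\begin{lem}\label{fibre}
Let $\Pi$ be a piece with center $z$, let $b\in\Pi$ be an $L$-point, and put
$n=\nu(z,|b-z|)$. If $\Pi$ is a node, let $\Pi_0=\Pi$. Otherwise let $\Pi_0$ be
any subset $\{r_1\leq|t-z|\leq r_2\}$ of $\Pi$, with $r_1=r_2$ allowed. Then
$q^{-1}(\Pi_0)$ has exactly $n$ connected components. Each of them maps onto
$\Pi_0$ and contains no loop. Enlarging $\Pi_0$ induces a bijection on the
components.
\end{lem}
\begin{proof}
The map $q$ is finite and \'etale over $\Pi_0$, so each component maps onto
$\Pi_0$. Let $\Sigma$ be the set of points $\eta_{z,r}$ in $\Pi_0$. It is a point
or a segment. By (c), $q^{-1}(\Sigma)$ consists of $n$ points or of $n$ disjoint
segments, each mapping onto $\Sigma$. The complement $\Pi_0\setminus\Sigma$ is a
disjoint union of open discs, and by (b) there is no fork above any of them.

Let $\gamma\subset q^{-1}(\Pi_0)$ be a loop, or an arc with both ends in
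$q^{-1}(\Sigma)$. Suppose that $q(\gamma)$ meets one of these open discs. Choose
$v\in\gamma$ whose image is in that disc and is minimal in $q(\gamma)$. As $q$
has finite fibres, both branches of $\gamma$ at $v$ are ascending. So $v$ is a
fork, a contradiction. Hence $\gamma\subset q^{-1}(\Sigma)$. Since the
components are arcwise connected, the lemma follows.
\end{proof}

\begin{rem}\label{galois}
Suppose that $L$ is the completed algebraic closure of a complete field over
which $P$ is defined. Let $V$ be one of the components of Lemma \ref{fibre},
with $\Pi_0$ a node or with $r_1=r_2$. Then the quotient of $V$ by any closed
subgroup of the Galois group which preserves $V$ is contractible. Indeed, either
$V$ is a point, or it is a compact strictly analytic curve without loops. In the
second case it has an equivariant strong deformation retraction onto a finite
tree, and the quotient of a finite tree by a finite group is a tree.
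\end{rem}

\subsection{Choosing good pairs in a family}\label{family}
Let $B$ be a normal special domain in which $\pi\neq0$. Let $P\in B[t,y]$ be
monic in $y$, and let $F_1,\dots,F_s\in B[t]$ be monic. We assume:
\begin{equation}\label{sep}
\parbox{0.85\textwidth}{at every geometric point of $\cY(B)$, the polynomial
$P(b,y)$ is separable whenever $|b|<1$ and $F_1(b)\neq0$.}
\end{equation}

Let $\Omega$ be an algebraic closure of the fraction field of $B$. Call a subset
of $\Omega$ \emph{stable} if it is invariant under the automorphisms of $\Omega$
over $B$. Any finite subset of $\Omega$ lies in a ring $B'[1/h]$, where
$0\neq h\in B$ and $B'$ is the normalization of $B$ in a finite normal
extension. A property of finitely many elements of $\Omega$ holds
\emph{generically} if, for suitable $B'$ and $h$, it holds for their values at
all geometric points of $\{h\neq0\}\subset\cY(B')$.

In this subsection, formulas are in the language of valued fields over $k$,
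without analytic symbols. We need one result of Hrushovski and Loeser: the space
of stably dominated types in the fibres of a relative algebraic curve is
definable \cite[Theorem 7.1.1 and Lemma 7.1.3]{HL}; see also the account in the
introduction of \cite{Duc}. The points above $\eta_{b,|c|}$ are such types.
Hence, \emph{for $P$ of bounded degree, $\nu(b,|c|)$ is a definable function of
$b$, $c$ and the coefficients of $P$.}

\begin{lem}\label{skolem}
Let $\psi(a,w)$ be a formula and let $\theta$ be a tuple from $\Omega$. There is
a finite stable set $W\subset\Omega$ such that, generically, if
$\psi(\theta,w)$ has a solution then it has one with all coordinates in $W$.
\end{lem}
\begin{proof}
For any tuple $a$ in a nontrivially valued algebraically closed field over $k$,
the algebraic closure of $k(a)$ is an elementary substructure. By compactness,
there are finitely many polynomials $Q(a,T)$ over $k$ with the following
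property. If $\psi(a,w)$ has a solution, then it has one in which each
coordinate is a root of some $Q(a,T)$ that is nonzero as a polynomial in $T$.
Let $W$ consist of the roots of the nonzero $Q(\theta,T)\in\Omega[T]$, together
with their conjugates. Choose $h$ so that the leading coefficients of these
polynomials are units of $B'[1/h]$.
\end{proof}

\begin{lem}\label{data}
There are finite stable sets $Z,D,M,\Phi\subset\Omega$ such that $Z$ contains
the roots of the $F_j$, such that $\Phi$ contains $D$ and all $b-z$ with
$b\in M$ and $z\in Z$, and such that generically:
\begin{itemize}
\item[(i)] $(Z,D)$ is good for $P$;
\item[(ii)] every piece contains an element of $M$;
\item[(iii)] the numbers $\nu(z,|b-z|)$, for $z\in Z$ and $b\in M$, depend only
on which of the inequalities $|\phi|\leq|\phi'|$ with $\phi,\phi'\in\Phi$ hold.
\end{itemize}
\end{lem}
\begin{proof}
By Lemma \ref{forks}, at each geometric point some set of bounded size satisfies
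\ref{good}(b): take a point in each disc that lies under a fork. The condition
is first order. So Lemma \ref{skolem} gives a set $Z$ which satisfies it
generically, and we add $0$ and the roots of the $F_j$.

The value group is o-minimal, so the definable functions $\nu(z,\cdot)$ have a
bounded number of discontinuities. A second use of Lemma \ref{skolem} gives a
set $D$ satisfying \ref{good}(c), and we add $1$ and the differences of the
elements of $Z$. By (\ref{sep}), \ref{good}(a) holds too.

The number of pieces is bounded and each piece has an $L$-point, so a third use
of Lemma \ref{skolem} gives $M$. Finally, (iii) can be arranged by quantifier
elimination in algebraically closed valued fields.
\end{proof}

\subsection{Cells in a family of curves}

\begin{lem}\label{sheets}
Let $Y\to T$ be a proper map of locally compact spaces, with a finite set $\cM$
of continuous sections. Suppose that every fibre has exactly $n$ connected
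components, each of which meets a section. For $x\in T$, let $\sim_x$ be the
relation on $\cM$ of meeting the same component of the fibre $Y_x$. Then
$\sim_x$ is locally constant in $x$. The map which sends a point of $Y_x$ to the
class of the sections meeting its component is locally constant on $Y$.
\end{lem}
\begin{proof}
Enclose the components of $Y_x$ in disjoint open sets $U_1,\dots,U_n$. For $x'$
near $x$, the $U_i$ cover $Y_{x'}$, and each section has its values at $x$ and
$x'$ in the same $U_i$. So all the sets $U_i\cap Y_{x'}$ are nonempty. As there
are $n$ of them, they are the components of $Y_{x'}$.
\end{proof}

\begin{prop}\label{relative}
Let $B$, $P$ and $F_1,\dots,F_s$ be as in Section \ref{family}, and suppose that
every finite $B$-algebra is decomposable. Then there is a nonzero $F\in B[t]$,
divisible by $F_1$, such that the subspace
\[
E=\{\,|t|<1,\ P=0,\ F\neq0\,\}
\]
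of the affine plane over $\cY(B)$ has a cell decomposition with each $|F_j|$
monomial on each cell.
\end{prop}
\begin{proof}
Take $Z,D,M,\Phi$ as in Lemma \ref{data}. A \emph{mark} is a pair
$(b,y)\in M\times\Omega$ with $P(b,y)=0$. Choose $B'$ and $h$ so that $B'[1/h]$
contains the four sets and the coordinates of the marks, and so that Lemma
\ref{data} holds on $U=\{h\neq0\}\subset\cY(B')$. Let $G$ be the group of
automorphisms of $B'$ over $B$. For a subgroup $H$, the map
$\cY(B')\to\cY(B'^H)$ is finite, and its geometric fibres are the $H$-orbits. So
$\cY(B'^H)=\cY(B')/H$ as topological spaces.

Since $Z$ is stable, a power of $\prod_{z\in Z}(t-z)$ lies in $B[1/h][t]$. Let
$F$ be the product of this power, of $F_1$, and of a large positive power of
$h$. Let $E'$ be the pullback of $E$ to $U$. It is defined over $U$ by $|t|<1$,
$t\notin Z$ and $P=0$, and $E=E'/G$.

\emph{Step 1: reduction to one piece.}
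The \emph{type} of $x\in U$ is the set of inequalities
$|\phi(x)|\leq|\phi'(x)|$, with $\phi,\phi'\in\Phi$, that hold at $x$. Let $T$ be
the set of points of a given type. It is locally closed. Over $T$ the pieces are
given by a fixed list of inequalities. Fix a piece $\Pi$, with center $z$, and
let $Y\subset E'$ be the set of points above $T$ with $t\in\Pi$.

The sets $Y$ form a partition of $E'$, and $G$ permutes them. A limit of points
of one type has either the same type or a type with more equalities. Over $T$,
nodes are closed and annuli are open. So we list the $G$-orbits of the sets $Y$
by decreasing number of equalities, with nodes before annuli when this number is
the same. Their images then form a filtered partition of $E$. Moreover, the
translates of $Y$ are open and closed in their union. Hence the image of $Y$ in
$E$ is $Y/H$, where $H$ is the stabilizer of $Y$. It suffices to decompose
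$Y/H$.

The group $H$ may move the center $z$. However, $|t-z|$ is $H$-invariant on $Y$,
since it equals $\min_{z'\in Z}|t-z'|$. The radius of the node, or the two radii
of the annulus, are of the form $|\delta|$ with $\delta\in D$, and they are
$H$-invariant functions on $T$.

\emph{Step 2: the sheets.}
Let $\cM$ be the set of marks $(b,y)$ with $b\in\Pi$. Membership in $\cM$ does
not depend on the point of $T$. Each element of $\cM$ is a continuous section of
$Y\to T$, and $H$ acts on $\cM$. By Lemma \ref{fibre} and Lemma \ref{data}(iii),
the geometric fibres of $Y\to T$ all have the same number $n$ of components. By
Lemma \ref{data}(ii), each component contains a mark. Marks are rational over
$\cH(x)$, so the Galois group of $\cH(x)$ preserves each component. Hence each
fibre $Y_x$ has $n$ components, and each of them contains a mark.

If $\Pi$ is a node, then $Y\to T$ is proper and Lemma \ref{sheets} applies. If
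$\Pi$ is an annulus, we apply that lemma locally on $T$ to the subsets
$\{r_1\leq|t-z|\leq r_2\}$ of $Y$ which contain all the marks in $\cM$. This is
allowed by Lemma \ref{fibre}, and the interiors of these subsets exhaust $Y$. In
both cases the following holds. For each equivalence relation $\sim$ on $\cM$,
the set $T_\sim=\{x\in T:\ \sim_x\text{ equals }\sim\}$ is open and closed in
$T$, and we have a continuous $H$-equivariant map
\[
\lambda\colon Y\longrightarrow\widetilde T:=\coprod_\sim\,T_\sim\times(\cM/{\sim}).
\]

If $\Pi$ is a node, put $Y^\flat=\widetilde T$ and $\Theta=\lambda$. If $\Pi$ is
an annulus with radii $|\delta|<|\delta'|$, put
\[
Y^\flat=\{(x,r)\in\widetilde T\times\bR:\ |\delta(x)|<r<|\delta'(x)|\},\qquad
\Theta=(\lambda,|t-z|).
\]
Then $\Theta\colon Y\to Y^\flat$ is proper, surjective and $H$-equivariant. By
Lemma \ref{fibre}, each fibre of the induced map $Y/H\to Y^\flat/H$ is a
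quotient of the kind considered in Remark \ref{galois}. So this induced map is
cell-like.

\emph{Step 3: the cells.}
The space $\widetilde T/H$ is the topological disjoint union of spaces
$T_\sim/H_1$, where $H_1\subset H$ is the stabilizer of a relation $\sim$
together with one of its classes. Fix one of these spaces. It is a subspace of
$\cY(B_1)$, with $B_1=B'^{H_1}$.

For large $N$, each $h^N\phi$ with $\phi\in\Phi$ lies in $B'$, and so it
satisfies a monic equation over $B$. By hypothesis, $\cY(B_1)$ has a cell
decomposition in which $h$ and the coefficients of these equations have monomial
absolute values. Subdivide so that on each cell all the functions attached to
these equations in Remark \ref{newton} are ordered.

Let $C$ be a cell on which $h\neq0$. Its preimage in $\cY(B')$ has connected
quotient $C$ by the finite group $H_1$. So this preimage has finitely many
components, which $H_1$ permutes transitively and which all map onto $C$. Let
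$C'$ be one of them. By Lemma \ref{roots}, each $|\phi|$ is on $C'$ the pullback
of a monomial function on $C$, and these functions are ordered. Hence the type
is constant on $C'$. As $C'$ is connected, it is contained in $T_\sim$ or
disjoint from it. Therefore $T_\sim/H_1$ is a union of cells.

Let $\tau\colon C\to\Delta$ be one of these cells, and let $C^+$ be the part of
$Y/H$ above $C$. The sets $C^+$ form a filtered partition of $Y/H$. Any product
of functions $|\phi|$ which is $H$-invariant on $T$ is monomial on $C$, as we see
on $C'$. This applies to the radii of $\Pi$.

If $\Pi$ is a node, then $C^+\to C\to\Delta$ is cell-like by (S3). If $\Pi$ is an
annulus, write $\log|\delta|=\ell\circ\tau$ and $\log|\delta'|=\ell'\circ\tau$,
where $\ell=-\infty$ is allowed. Then $(\tau,\log|t-z|)$ maps $C^+$ onto the
relatively open convex polyhedron
\[
\{(v,u)\in\Delta\times\bR:\ \ell(v)<u<\ell'(v)\}.
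\]
This map is the composition of two cell-like maps, so it is cell-like. In both
cases $C^+$ is a cell, and $|t-z|$ is monomial on it.

Finally, the roots of $F_j$ are in $Z$. So by (\ref{distance}) we have
$|F_j|=|t-z|^{n_j}w_j$ on $Y$, where $w_j$ is a product of functions $|z-z'|$.
Since $|F_j|$ and $|t-z|$ are $H$-invariant, so is $w_j$. Hence $|F_j|$ is
monomial on $C^+$.
\end{proof}

\section{Cell decomposition}\label{decomp}

\subsection{Making the curves algebraic}
The two lemmas below adapt the method of \cite[Expos\'es IV, V]{Gab} to special
algebras.

\begin{lem}\label{epp}
Let $A$ be special, with $\cY(A)$ nonempty. After a finite extension of $k$,
there are $h\in A$ with $d(A/h)<d(A)$, and finite $A$-algebras $A_1,\dots,A_l$,
with the following properties. Each $A_i$ is a normal domain in which
$\pi\neq0$, each $A_i/\pi$ is reduced, and $\coprod\cY(A_i)\to\cY(A)$ is a
homeomorphism over $\{h\neq0\}$.
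\end{lem}
\begin{proof}
Let the $A_i$ be the normalizations of those irreducible components of $\Spec A$
on which $\pi\neq0$. Choose $h$ outside the minimal primes of $A[1/\pi]$, and
such that the reduced ring of $A[1/\pi h]$ is normal. All the statements then
hold, except perhaps the reducedness of $A_i/\pi$. Since $A_i$ is normal, this
reducedness means that $\pi$ is a prime element of $(A_i)_\fp$ for each minimal
prime $\fp$ of $\pi A_i$.

Epp's theorem \cite{Epp}, \cite[Tag 09F9]{St} says that ramification index one
can be achieved by a finite extension of $k$, followed by normalization,
provided that the following holds when $\kt$ has characteristic $p>0$: the field
$\kappa_\infty=\bigcap_n\kappa^{p^n}$ is separable algebraic over $\kt$, where
$\kappa$ is the residue field of $\fp$. To check this, let $N$ be the
normalization of $A_i/\fp$. A nonzero element of $\kappa_\infty$ has valuation
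zero at each height one prime of $N$. So $\kappa_\infty\subset N$, and
$\kappa_\infty$ embeds in the quotient of $N$ by a maximal ideal. That quotient
is finite over the perfect field $\kt$.

As $\kt$ is perfect, ramification index one implies formal smoothness, and this
persists under further finite extensions. So one extension of $k$ serves for all
$i$ and $\fp$. Over that extension we repeat the construction of the $A_i$ and
of $h$.
\end{proof}

\begin{defn}
A special algebra $A$ is \emph{prepared} if it is a normal domain in which
$\pi\neq0$, if $A/\pi$ is reduced, and if $A/J$ is a smooth $\kt$-algebra and a
domain. To \emph{shrink} $A$ is to replace it by $A\{1/g\}$ with $g\notin J$.
\end{defn}

Shrinking preserves being prepared, since $A\to A\{1/g\}$ is regular and the
spectrum of $A\{1/g\}$ is connected. It does not change $d(A)$ or $e(A)$.

\begin{lem}\label{algebraize}
Let $A$ be prepared, with $e(A)<d(A)$, and let $f_1,\dots,f_r\in A$. After
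shrinking $A$, there are a normal special domain $B$ with $d(B)=d(A)-1$, a finite
injective homomorphism $B[[t]]\to A$, and polynomials $P,F_1,\dots,F_s$ as in
Section \ref{family}, such that:
\begin{itemize}
\item[(i)] over the subset $\{F_1\neq0\}$ of $\cY(B[[t]])$, the space $\cY(A)$
is isomorphic to the cover $P=0$;
\item[(ii)] each $f_i$ satisfies a monic equation over $B[[t]]$, each nonzero
coefficient of which is the product of a unit, a power of $\pi$, and one of the
$F_j$.
\end{itemize}
\end{lem}
\begin{proof}
Put $d=d(A)$, $e=e(A)$ and $m=d-e\geq1$. A bar denotes reduction modulo $\pi$.

\emph{Step 1: a finite projection.}
The prime $J/\pi A$ has height $m$ in $\bar A$. After shrinking, there are
$\rho_1,\dots,\rho_m\in J$ such that $J$ is the radical of $(\pi,\rho)$, and
there are $x_1,\dots,x_e\in A$ such that $A/J$ is \'etale over $\kt[x]$. Let
$B_0$ be the $\pi$-adically complete \'etale lift of $A/J$ over $R\la x\ra$. As
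$A$ is $J$-adically complete, the map $B_0\to A/J$ lifts to an
$R\la x\ra$-homomorphism $B_0\to A$. We obtain a homomorphism
\[
\Lambda:=B_0[[\rho_1,\dots,\rho_m]]\longrightarrow A .
\]
It is finite, because $A/(\pi,\rho)$ is finite over $A/J$. The ring $\Lambda$ is
a regular domain of dimension $d+1$, so the homomorphism is injective. In the
same way, the domain $\bar\Lambda$ embeds in $\bar A/\fp$ for each minimal prime
$\fp$ of $\bar A$. Let $\kappa_\fp$ be the fraction field of $\bar A/\fp$.

\emph{Step 2: separability.}
We arrange that each $\kappa_\fp$ is separable over the fraction field of
$\bar\Lambda$. There is nothing to do unless $\kt$ has characteristic $p>0$. In
that case, $u=(x,\rho)$ is a $p$-basis of $\bar\Lambda$. The degree of
imperfection is invariant under finite field extensions, so each module of
differentials $\Omega_{\kappa_\fp}$ has dimension $d$. Choose
$h_1,\dots,h_d\in A$ whose differentials form a basis of every
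$\Omega_{\kappa_\fp}$. This is possible: choose the elements in
$\prod\kappa_\fp$, and clear denominators with $p$-th powers.

For $g=\rho_1^{pN}$ we have $d(u_i+gh_i)=du_i+g\,dh_i$ in $\Omega_{\kappa_\fp}$.
The determinant of these $d$ differentials with respect to the $dh_i$ is the
value at $g$ of a monic polynomial over $\kappa_\fp$ which does not depend on
$N$. The powers of $\rho_1$ are distinct in $\kappa_\fp$. So for large $N$ the
determinant is nonzero for every $\fp$.

Replace $u_i$ by $u_i+gh_i$. This does not change the $x_i$ modulo $J$. By
Nakayama's lemma it does not change the ideal $(\pi,\rho)$. So Step 1 applies to
the new elements. Their differentials span each $\Omega_{\kappa_\fp}$, and this
gives the separability.

\emph{Step 3: preparation.}
Since $\bar A$ is reduced, $A\otimes_\Lambda\Lambda_{(\pi)}$ is now finite and
\'etale over the discrete valuation ring $\Lambda_{(\pi)}$. The residue field of
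the latter is infinite, so this algebra has a generator, which we may take in
$A$. Its characteristic polynomial $P_0$ lies in $\Lambda[y]$, and the
discriminant $a_1$ of $P_0$ is not divisible by $\pi$. By normality,
\[
A[1/a_1]=\bigl(\Lambda[y]/(P_0)\bigr)[1/a_1].
\]

Choose monic equations for the $f_i$ over $\Lambda$. Divide their nonzero
coefficients by the largest possible powers of $\pi$, and call the results
$a_2,\dots,a_s$. Put $t=\rho_m$. After a substitution
$\rho_i\mapsto\rho_i+t^{c_i}$ for $i<m$, the series $\bar a_j(0,\dots,0,t)$ are
all nonzero \cite[VII, \S3]{Bou}. Shrink $A$ and $B_0$ so that their lowest
nonzero coefficients become units. Put $B=B_0[[\rho_1,\dots,\rho_{m-1}]]$, so
that $\Lambda=B[[t]]$. By Weierstrass Preparation, each $a_j$ is a unit times a
monic polynomial $F_j\in B[t]$ which is regular in $t$. This gives (ii).

\emph{Step 4: approximation.}
Apply Weierstrass Division by $tF_1^2$ to the non-leading coefficients of $P_0$.
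We obtain $P\in B[t,y]$, monic in $y$ of the same degree as $P_0$, with
$P\equiv P_0\bmod ta_1^2$. In the $t$-adically complete ring
$\Lambda[y]/(P_0)$, the element $P_0'(y)$ divides $a_1$. So $P(y)$ is a multiple
of $tP_0'(y)^2$, and $P'(y)$ is a unit times $P_0'(y)$. By Newton's method, $P$
has a root $y^*$ in this ring with $y^*\equiv y\bmod tP_0'(y)$.

Take a geometric point of $\cY(\Lambda)$ with $F_1\neq0$, and let $y_i$ be the
roots of $P_0$ there. They lie in the valuation ring. So the corresponding values
$y_i^*$ satisfy
\[
|y_i^*-y_i|<|P_0'(y_i)|\leq|y_i-y_j|\qquad(j\neq i).
\]
Hence the $y_i^*$ are distinct, and they are all the roots of $P$. This proves
(\ref{sep}). It also shows that $y\mapsto y^*$ is an isomorphism between the two
finite \'etale covers of $\{F_1\neq0\}$, which proves (i).
\end{proof}

\subsection{The decomposition theorems}

\begin{thm}\label{CDspecial}
Every special algebra is decomposable.
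\end{thm}
\begin{proof}
We use induction on $(d,e)=(d(A),e(A))$, ordered lexicographically, for all
finite extensions of $k$ at once. We may assume that $\cY(A)$ is nonempty. Let
$f_1,\dots,f_r\in A$. The inductive hypothesis allows two reductions.
\begin{itemize}
\item[(A)] If $d(A/h)<d$, it suffices to decompose the open set $\{h\neq0\}$,
since its complement is $\cY(A/h)$.
\item[(B)] If $\dim A/(J,g)<e$, it suffices to treat $A\{1/g\}$. Indeed, the
complement of its generic fibre is $\cY(\widehat A_g)$, and we have
$d(\widehat A_g)\leq d$ and $e(\widehat A_g)<e$.
\end{itemize}
Take $h$ and the $A_i$ from Lemma \ref{epp}. We have $d(A_i)\leq d$ and
$e(A_i)\leq e$. In a cell decomposition of $\cY(A_i)$ with $|h|$ monomial, the
set $\{h\neq0\}$ is a union of cells. So by (A) we may assume that $A$ is a
normal domain with $A/\pi$ reduced.

Choose $g$ which vanishes on no $e$-dimensional component of $\Spec A/J$, and
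such that $(A/J)[1/g]$ is smooth of pure dimension $e$. Then $A\{1/g\}$ is a
finite product of prepared algebras. So by (B) we may assume that $A$ is
prepared, and we are free to shrink it.

\emph{Case 1: $e=d$.}
Then $J/\pi A$ is a minimal prime of the reduced ring $A/\pi$. After shrinking,
$J=\pi A$, and each nonzero $f_i$ is a unit times a power of $\pi$. So the
$|f_i|$ are constant, and $\cY(A)$ is the generic fibre of a smooth affine formal
scheme over $K^\circ$. By \cite[Theorem 5.2]{Ber2}, it has a strong deformation
retraction onto a finite set. Its components are compact and contractible, so
they are cells of rank $0$.

\emph{Case 2: $e<d$.}
Apply Lemma \ref{algebraize}. Finite $B$-algebras have generic fibres of
dimension less than $d$, so they are decomposable. Let $F$ be given by
Proposition \ref{relative}. It is nonzero in the domain $A$, so by (A) it
suffices to decompose the subset $\{F\neq0\}$ of $\cY(A)$. By Lemma
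\ref{algebraize}(i) this is the space $E$ of the proposition. It has a cell
decomposition in which the $|F_j|$ are monomial. By Lemma \ref{algebraize}(ii),
Remark \ref{newton} and Lemma \ref{roots}, the $|f_i|$ become monomial after
subdividing.
\end{proof}

\begin{thm}[Cell decomposition]\label{CD}
Let $X_1,\dots,X_l\subset(K^\circ)^n$ be definable, and let $f_1,\dots,f_r$ be
terms in $n$ variables. Then $\bD^n$ has a cell decomposition such that each
$X_j^\an$ is a union of cells and each $|f_i|$ is monomial on each cell. All the
cells have rank at most $n$.
\end{thm}
\begin{proof}
By quantifier elimination we may add terms to the list so that each $X_j^\an$ is
a Boolean combination of sets $\{|f_i|\leq|f_{i'}|\}$. Take the filtered
partition of Lemma \ref{charts}, and consider a chart $(A,b,T)$ for one of its
parts. Apply Theorem \ref{CDspecial} to $b$, to the elements of $A$ which define
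$T$, and to numerators for the $f_i$. After subdividing, $T$ is a union of cells,
and on each of these cells the $|f_i|$ are monomial and ordered. Transporting
these cells to $\bD^n$, for all the charts, gives the decomposition.

By the Vietoris--Begle theorem, a cell $C$ of rank $d$ has the same sheaf
cohomology with compact supports as $\bR^d$. So $d\leq\dim C$, and
$\dim\bD^n\leq n$ by \cite[Theorem 3.2.6]{Ber1}.
\end{proof}

\section{Topological results}\label{results}

\subsection{Local contractibility and finiteness}
A space is called \emph{locally contractible} if each neighborhood of a point
contains a smaller one which contracts inside it. Every ANR has this property.

\begin{thm}[Tame topology]\label{main}
Let $X\subset(K^\circ)^n$ be definable.
\begin{itemize}
\item[(i)] If $X$ is locally closed, then $X^\an$ is an ANR, and hence locally
contractible. Its integral sheaf cohomology with compact supports is finitely
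generated.
\item[(ii)] If $X$ is closed, then $X^\an$ has the homotopy type of a finite CW
complex of dimension at most $n$. For any cell decomposition of $X^\an$, the
complex can be taken to have one $d$-cell for each cell of rank $d$.
\end{itemize}
\end{thm}
\begin{proof}
Suppose first that $X$ is closed. By Theorem \ref{CD} and Corollary
\ref{finiteshape}, there is an equivalence $X^\an\to Q$ with $Q$ a finite complex
as in (ii). By Example \ref{examples}(1), each point of $X^\an$ has a basis of
neighborhoods which are Berkovich spaces of closed definable sets. The same
argument applies to these neighborhoods. So $X^\an$ is an ANR by Proposition
\ref{ANR}. Hence $X^\an\to Q$ is a homotopy equivalence.

If $X$ is locally closed, then each point of $X^\an$ has a neighborhood in
$X^\an$ which is the Berkovich space of a closed definable set. Being an ANR is a
local property \cite[Chapter IV]{Bor}, so $X^\an$ is an ANR. The statement about
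cohomology follows from the long exact sequences of the filtration by cells.
\end{proof}

\begin{cor}
Let $\phi\colon Y\to V$ be a morphism from a compact strictly $k$-analytic space
to a strictly $k$-affinoid space. Then the image of $Y_K$ in $V_K$ is a compact
ANR with the homotopy type of a finite CW complex.
\end{cor}
\begin{proof}
Embed $V$ in a unit polydisc and use Example \ref{examples}(2).
\end{proof}

\subsection{Sublevel sets and special formal schemes}

\begin{thm}\label{sublevel}
Let $X$ be a closed definable set, and let $f_1,\dots,f_r$ be terms. Let
$g\colon X^\an\to\bR_{\geq0}$ be a continuous function which is equal, at each
point, to one of the $|f_i|$. Assume that the sets $\{g\leq s\}$ with
$s\in|K^\times|$ are Berkovich spaces of definable sets, as is the case for
$g=\max|f_i|$. Then there is a finite set $\Xi\subset\bR$ such that
\[
\{g\leq s\}\ \subset\ \{g\leq s'\}
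\]
is a homotopy equivalence whenever $s<s'$ are in $|K^\times|$ and
$[s,s']\cap\Xi$ is empty. For every $c>0$, the space $\{g<c\}$ has the homotopy
type of a finite CW complex.
\end{thm}
\begin{proof}
By Theorem \ref{CD} and Lemma \ref{roots}, $X^\an$ has a cell decomposition with
$g$ monomial on each cell. Let $\Xi$ contain the values of $g$ on the cells where
it is constant. On another cell $\tau\colon C\to\Delta$, of rank $d$, we have
$\log g=\ell\circ\tau$ with $\ell$ affine and nonconstant. The nonempty fibres of
$\ell$ on $\Delta$ are homeomorphic to $\bR^{d-1}$. By semialgebraic triviality,
$\ell$ is a trivial fibration over each interval which avoids a certain finite
set. We add the exponentials of the elements of these finite sets to $\Xi$.

Suppose that $[s,s']$ avoids $\Xi$. Then each set $C\cap\{s<g\leq s'\}$ is either
empty or has a cell-like map onto $\bR^{d-1}\times[0,\infty)$. Add these sets to
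$\{g\leq s\}$ in the order of the decomposition. At each stage we have a compact
set, and by Lemma \ref{attach}(ii) each step is an equivalence. Both sublevel
sets are compact ANRs by Theorem \ref{main}, so their inclusion is a homotopy
equivalence.

For the last statement, take $s<c$ in $|K^\times|$ such that $[s,c)$ avoids
$\Xi$. Every compact subset of $\{g<c\}$ lies in some $\{g\leq s'\}$ with
$s'<c$. So $\{g\leq s\}\subset\{g<c\}$ is a weak homotopy equivalence. Both
spaces are ANRs, so it is a homotopy equivalence. Now apply Theorem
\ref{main}(ii).
\end{proof}

\begin{cor}\label{special}
For every special algebra $A$, the space $\cY(A)$ is an ANR with the homotopy
type of a finite CW complex. In particular this holds for the analytic Milnor
fibres of schemes of finite type over $R$, with arbitrary singularities.
\end{cor}
\begin{proof}
We may write $A$ as a quotient of $A_{m,n}$ with $n\geq1$. Apply Theorem
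\ref{sublevel} to the closed set of Example \ref{examples}(3), with
$g=\max|\rho_j|$ and $c=1$.
\end{proof}

\begin{rem}\label{limits}
Our results fall short of a full analytic version of \cite{HL} in three ways.

(i) Theorem \ref{CD} holds for all definable sets. However, we prove local
contractibility only for the locally closed ones, and finiteness of the homotopy
type only for the closed ones and for those of Theorem \ref{sublevel}. We do not
construct a retraction onto a skeleton.

(ii) The coordinates in Lemma \ref{algebraize} depend on the algebra, so the cell
decomposition need not be compatible with a given projection. Apart from Theorem
\ref{sublevel}, we obtain no finiteness statement for the homotopy types in a
definable family.

(iii) The coefficients and parameters must lie in a discretely valued field with
countable residue field. Discreteness is used for the excellence of special
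algebras and for Epp's theorem. Countability makes our spaces metrizable. We do
not treat the more general Weierstrass systems of \cite{CL}.
\end{rem}

\end{document}
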